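\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\up}{{\uparrow}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1:}\ }
\title{The field-induced gap of the Heisenberg antiferromagnetic chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1997, Oshikawa and Affleck predicted how the spin-$1/2$ Heisenberg antiferromagnetic chain responds to a weak magnetic field whose staggered component has size $h$. We prove the exponents they predicted. For a field of total size $O(h)$, and uniformly over long even rings, the following hold as $h\to0$.
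\begin{itemize}
\item[(i)] The spectral gap is $h^{2/3+o(1)}$. The best previous lower bound was linear in $h$.
\item[(ii)] The staggered magnetization is $h^{1/3+o(1)}$, and the ground state energy per site is lowered by $h^{4/3+o(1)}$.
\item[(iii)] All three quantities are determined, up to bounded factors, by the zero-field two-point function. In particular, the square of the gap is comparable to $h$ times the staggered magnetization.
\end{itemize}
\end{abstract}

\section{Introduction}

\subsection{Overview}

The spin-$1/2$ Heisenberg antiferromagnet on a ring of even length $N$, in a magnetic field $b=(b_j)$ with $b_j\in\R^3$, has Hamiltonian
\begin{equation}\label{e.H}
H(b):=\sum_{j\in\Z/N\Z}S_j\cdot S_{j+1}-\sum_{j\in\Z/N\Z}b_j\cdot S_j\,.
\end{equation}
Let $\Delta(b)$ be the difference between its two lowest eigenvalues, counted with multiplicity. Without a field, this gap closes as $N\to\infty$ \cite{LSM}. Dender et al.\ \cite{Dender} observed that copper benzoate, which is well described by such chains, acquires in an applied field $B$ a gap growing like $B^{0.65}$. Oshikawa and Affleck \cite{OA,AO} attributed this to the alternation of the crystal axes, which leads to the effective field
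\begin{equation}\label{e.OA}
b_j=B\,e_x+(-1)^j\kappa B\,e_z
\end{equation}
for some $\kappa>0$. By bosonization, they predicted the exponent $2/3$ for the gap and $1/3$ for the staggered magnetization.

The Hamiltonian with the field \eqref{e.OA} has no known exact solution. Rigorous renormalization gives anomalous gap exponents for weakly interacting fermions \cite{BM}, but the isotropic chain is outside that regime. A gap of order at least $B$ follows from recent work of Rayudu and Takahashi \cite{RT} and of Bravyi, Gosset, Liu and Wong \cite{BGLW} on Hamiltonians with the Lee--Yang property. To our knowledge, the following is the best lower bound available.

\begin{theorem}[\cite{BGLW}]
If $(-1)^jb_j^z\ge h$ for all $j$, then $\Delta(b)\ge h$.
\end{theorem}

This holds on every bipartite graph and is attained by non-interacting spins, so it does not see the critical fluctuations responsible for the exponent $2/3$.

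The analogous questions for the critical planar Ising model have been settled. The magnetization exponent and the near-critical scaling limit are due to Camia, Garban and Newman \cite{CGNa,CGNb}, and the mass exponent to Camia, Jiang and Newman \cite{CJN}; see also \cite{KR}. There the field couples to the areas of FK clusters, and the FK measure with a field is positively associated. The Heisenberg chain is also related to an FK model, with $q=4$ \cite{AN}. In proving the prediction of Oshikawa and Affleck, we face three additional difficulties.
\begin{enumerate}
\item A staggered field couples to the {\bf lengths of the interfaces} between clusters. These are not monotone functions of the configuration, and we have no FKG inequality for the interfaces once the field is on.
\item The interfaces give direct access only to excitations which change the total spin $S^z$, while the gap involves {\bf all excitations}.
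\item The {\bf uniform component} of \eqref{e.OA} destroys the conservation of $S^z$, as well as the usual reflection positivity in space.
\end{enumerate}

\subsection{Main statements}

Let $E(b)$ be the ground state energy, and let $\langle\cdot\rangle_b$ denote the expectation in the ground state, which will always be unique. Set
\[
W(b):=E(0)-E(b),\qquad m_j(b):=(-1)^j\langle S_j^z\rangle_b\,.
\]

\begin{theorem}\label{th.OA}
Fix $\kappa>0$ and let $b$ be given by \eqref{e.OA}. As $B\searrow0$, uniformly in even $N\ge B^{-3}$ and in $j$,
\[
\Delta(b)=B^{2/3+o(1)},\qquad m_j(b)=B^{1/3+o(1)},\qquad W(b)/N=B^{4/3+o(1)}.
\]
The same holds for the purely staggered field $b_j=(-1)^jBe_z$.
\end{theorem}

We deduce this from a more precise statement. Define the zero-field two-point function and a length scale by
\[
G(n):=\limsup_{N\to\infty}4(-1)^n\langle S_0^zS_n^z\rangle_0\,,\qquad
L(h):=\min\{n\ge1:\ h^2n^4G(n)\ge1\}.
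\]
Call a field {\bf $(h,K)$-staggered} if $(-1)^jb_j^z\ge h$ and $|b_j|\le Kh$ for all $j$. No periodicity is assumed. We write $f\asymp g$ when $f/g$ is bounded away from $0$ and $\infty$.

\begin{theorem}\label{th.main}
One has $L(h)=h^{-2/3+o(1)}$ as $h\searrow0$. There is $h_0>0$ such that, for $0<h\le h_0$, every even $N\ge L(h)^3$ and every $(h,K)$-staggered field $b$,
\[
\Delta(b)\asymp\frac1{L(h)},\qquad m_j(b)\asymp\frac1{hL(h)^2},\qquad \frac{W(b)}N\asymp\frac1{L(h)^2},
\]
with constants depending only on $K$. In particular, $\Delta(b)^2\asymp h\,m_j(b)$.
\end{theorem}

Theorem \ref{th.OA} follows, since \eqref{e.OA} is $(\kappa B,1+1/\kappa)$-staggered.

\begin{remark}
Oshikawa and Affleck also predicted a factor $|\log h|^{1/6}$ in the gap. We do not prove this, but Theorem \ref{th.main} reduces it to a statement at zero field. If $G(n)\asymp n^{-1}\sqrt{\log n}$, as predicted in \cite{AGSZ}, then $\Delta\asymp h^{2/3}|\log h|^{1/6}$ and $m_j\asymp(h|\log h|)^{1/3}$.
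\end{remark}

The values of the exponents come from the following result. Let $\pi_2(r)$ be the probability that the critical FK model on $\Z^2$ with $q=4$ has a primal arm and a dual arm from the origin to distance $r$.

\begin{theorem}[\cite{Chen,DM}]\label{th.input}
One has $\pi_2(r)=r^{-1/2+o(1)}$. Moreover, there are $\alpha\in(0,1)$ and $C<\infty$ such that $\pi_2(r)\le C(R/r)^\alpha\pi_2(R)$ for $1\le r\le R$.
\end{theorem}

The first assertion is Theorem 1.2 of Chen et al.\ \cite{Chen}, which builds on \cite{DKLM}. The second combines quasi-multiplicativity with the bound of \cite{AB} on the dimension of interfaces; see Section 2 of \cite{DM}.

\subsection{Brief outline of proofs}

\begin{itemize}
\item In Section \ref{s.loops}, we show at zero field that, with high probability, {\it every} interface crossing an annulus of size $L(h)$ has length at least of order $1/h$. An interface has many chances to gain this length in mesoscopic squares. Each chance is estimated by a conditional second moment argument, as was done for cluster areas in Lemma 3.1 of \cite{CGNb}.
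\item In Section \ref{s.energy}, we show that the field changes the free energy by an amount of order one in each space-time square of size $L(h)$.
\item In Section \ref{s.gap}, these two facts and a chessboard estimate show that changing $S^z$ costs energy at least $c/L(h)$. The Lee--Yang theorem, applied along an axis {\it perpendicular} to the field, shows that no other excitation is cheaper. It also leads to the matching upper bound.
\item In Section \ref{s.general}, we pass to general fields by a Harnack inequality for excitation energies, proved by making the field complex.
\end{itemize}

\section{Lengths of loops at zero field}\label{s.loops}

Constants $c,C>0$ are absolute unless stated otherwise. Distances in space-time use the supremum norm, $\Lambda_r(x)$ is the open square of radius $r$ around $x$, and $\Lambda_r=\Lambda_r(0)$. We omit the rounding of radii.

\subsection{The loop representation}

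We recall the representation of \cite{AN}; see also \cite{ADW}. On the torus of width $N$ and height $\beta$, place Poisson {\it marks} with intensity $1/2$ on the vertical lines of half-integer abscissa. For a mark at $(j+\frac12,t)$, cut the vertical lines $j$ and $j+1$ at time $t$. Join the two lower ends by a horizontal bar, and the two upper ends by another. The integer lines are thus decomposed into loops. The length $|\gamma|$ of a loop or an arc is its vertical length, and space-time integrals are taken over the integer lines.

Give each loop a sign $\sigma=\pm1$, with $\sigma(j,t)$ standing for $2(-1)^jS_j^z$. For $b_j=(-1)^jg_je_z$,
\begin{equation}\label{e.loop}
e^{-\beta N/4}\Tr e^{-\beta H(b)}=\E_{\rm Poisson}\Bigl[\sum_\sigma e^{\frac12\int g\sigma}\Bigr]
=\E_{\rm Poisson}\Bigl[\prod_\ell2\cosh\Bigl(\frac12\int_\ell g\Bigr)\Bigr].
\end{equation}
Write $b^h$ for the field with $g\equiv h$, and $\P_h$ for the corresponding probability measure on signed loops. The law of the loops under $\P_h$ has density $F_h/\E_0[F_h]$ with respect to their law under $\P_0$, where
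\begin{equation}\label{e.F}
F_h:=\prod_\ell\cosh(h|\ell|/2),\qquad\text{and}\qquad W(b^h)=\lim_{\beta\to\infty}\frac1\beta\log\E_0[F_h].
\end{equation}
Orient the loops upwards on even lines and downwards on odd lines. Let ${\rm wind}(\ell)$ be the winding number of $\ell$ in the time direction. The total spin $S^z=\sum_jS_j^z$ is represented by
\begin{equation}\label{e.wind}
S^z=\frac12\sum_\ell\sigma(\ell)\,{\rm wind}(\ell),\qquad\text{while}\qquad\sum_\ell{\rm wind}(\ell)=0.
\end{equation}

Color the strip between the lines $j$ and $j+1$ black for even $j$ and white for odd $j$. A mark cuts its own strip and joins the two neighboring ones, so the loops separate black from white. By Euler's formula, the black region under $\P_0$ has a density between $1/4$ and $4$ with respect to the continuum FK measure on the torus with $q=4$, cut rate $1/4$ and bridge rate $1$. These rates are self-dual, and there is a unique infinite-volume measure $\phi$ \cite{DLM}. We use the following properties of these FK measures.
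\begin{itemize}
\item[(P1)] They satisfy the FKG inequality, the domain Markov property and the comparison of boundary conditions. A horizontal shift by one exchanges the roles of the two colors.
\item[(P2)] There is $r_0$ such that a horizontal or vertical rectangle of width $r\ge r_0$ is crossed lengthwise by a black path with probability at least $c$, whatever the configuration at distance more than $r$ from it. Here $c$ depends only on the aspect ratio.
\item[(P3)] For $r\ge r_0$ and any event $\mathcal A$ in $\Lambda_r$, its probability given the configuration outside $\Lambda_{2r}$ lies between $c\,\phi(\mathcal A)$ and $C\phi(\mathcal A)$.
\item[(P4)] The number of crossings of $\Lambda_{2r}\setminus\Lambda_r$ by loops is tight, uniformly in $r\ge r_0$ and in the configuration outside $\Lambda_{4r}$.
\end{itemize}
Property (P2) is the RSW theorem for the quantum FK model; see Theorem 1.5 and Section 5 of \cite{DLM}. Properties (P3) and (P4) are standard consequences of (P1) and (P2). Their derivations, in Theorem 5 of \cite{DST} and Section 2 of \cite{Chen}, do not depend on the lattice. The same properties hold for the critical model on $\Z^2$ \cite{DST}.

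\subsection{Crossings are long}

Let $\pi(r)$ be the $\phi$-probability that the loop through $0$ leaves $\Lambda_r$, and let $M(r):=r^2\pi(r)$. Say that $\Lambda_{5R}(x)$ is {\bf $\eps$-light} if it contains an arc of a loop from $\overline{\Lambda_R(x)}$ to $\partial\Lambda_{4R}(x)$ of length at most $\eps M(R)$. The aim of this section is to establish two propositions.

\begin{proposition}\label{pr.pi}
One has $\pi(r)\asymp\pi_2(r)$ and $G(n)\asymp\pi(n)^2$. Consequently $L(h)=h^{-2/3+o(1)}$ and, for small $h$,
\begin{equation}\label{e.scale}
hM(L(h))\asymp1,\qquad\pi(r)\le C\Bigl(\frac R{1\vee r}\Bigr)^\alpha\pi(R)\quad\text{whenever }1\vee r\le R.
\end{equation}
\end{proposition}

\begin{proposition}\label{pr.light}
For each $\theta>0$ there is $\eps>0$ such that, for all large $R$ and any configuration outside $\Lambda_{5R}$, the conditional FK probability that $\Lambda_{5R}$ is $\eps$-light is at most $\theta$.
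\end{proposition}

A {\it chord} of an open square $Q$ is an arc of a loop which lies in $Q$ except for its endpoints $u,v\in\partial Q$. Its {\it aperture} is $|u-v|$. It divides $Q$ into a part $Q^{\rm b}$ on its black side and a part $Q^{\rm w}$ on its white side. Each of these is bounded by the chord and by an arc of $\partial Q$.

We need three lemmas, which together are a two-arm version of Kesten's separation argument \cite{Kesten}. We state them first and prove them afterwards. Below, $r_1$ is a large fixed multiple of $r_0$.

\begin{lemma}\label{l.close}
Let $r_1\le d\le r$. Let $\gamma$ be a chord of a square $Q$ of radius at least $r$, with endpoint $u$ and aperture at most $d$. Given $\gamma$ and the configuration outside $\Lambda_r(u)$, the loop containing $\gamma$ leaves the $r$-neighborhood of $Q$ with probability at most $C(d/r)^c$.
\end{lemma}

\begin{lemma}\label{l.glue}
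There is $a>0$ with the following property. Let $r_1\le d,d'\le r$, and let $\gamma,\gamma'$ be chords of squares $Q,Q'$ with apertures at least $d,d'$. Suppose that ${\rm dist}(Q,Q')\ge r$ and $Q'\subset\Lambda_{10r}(u)$, where $u$ is an endpoint of $\gamma$. Given both chords and the configuration outside $\Lambda_{20r}(u)$, the following hold with probability at least $c(dd'/r^2)^a$:
\begin{itemize}
\item[(i)] $\gamma$ and $\gamma'$ belong to the same loop;
\item[(ii)] if $Q$ has radius at least $20r$, the continuation of $\gamma$ beyond $u$ runs through all of $\gamma'$ before leaving the $20r$-neighborhood of $Q$.
\end{itemize}
\end{lemma}

Fix $\delta\in(0,1)$ so that the bound in Lemma \ref{l.close} is at most $2^{-a-1}$ when $d=\delta r$. Put $\rho_0=r_1/\delta$. Let $\tilde\pi(\rho)$ be the probability that $0$ lies on a chord of $\Lambda_\rho$ with aperture at least $\delta\rho$.

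\begin{lemma}\label{l.sep}
For every $r\ge\rho_0$, there is $\rho\in[\rho_0,r]$ such that $(\rho/r)^a\tilde\pi(\rho)\ge c\,\pi(r)$.
\end{lemma}

The first two lemmas use the same observation. A {\it corridor} is a cyclic chain of $n$ rectangles, of bounded aspect ratio and width at least $r_0$, such that lengthwise crossings of consecutive rectangles must meet. Its support $\mathcal C$ is the union of the rectangles, each enlarged on all sides by its width. Suppose that one or two chords have been revealed, that their endpoints are outside $\mathcal C$, and that no enlarged rectangle meets both chords. Let $V$ be a union of components of $\mathcal C$ minus the chords, which touches the chords only on their black sides. Then
\begin{equation}\label{e.corridor}
\begin{minipage}{0.85\textwidth}
given the chords and the configuration outside $V$, with probability at least $c^n$ there is a closed curve following the corridor which is black wherever it lies in $V$.
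\end{minipage}
\end{equation}
Indeed, the black side of a chord is connected, so it acts on $V$ as a wired boundary. Declare $\mathcal C\setminus V$ black. By (P1), the resulting configuration dominates the free measure in each enlarged rectangle. Now apply (P2) and FKG. The same holds with the colors exchanged.

\pf{Lemma \ref{l.close}}
One of the two arcs of $\partial Q$, say $I$, lies in $\overline{\Lambda_d(u)}$. By symmetry, assume that it bounds $Q^{\rm b}$. For each $k\ge1$ with $4^{k+1}d\le r$, take a corridor with a bounded number of rectangles going around the annulus $\Lambda_{4^{k+1}d}(u)\setminus\Lambda_{4^kd}(u)$. The set $V=\mathcal C\setminus\overline{Q^{\rm b}}$ touches $\gamma$ only on its white side. By \eqref{e.corridor}, except with probability $C(d/r)^c$, one of these annuli contains a circuit which is white outside $\overline{Q^{\rm b}}$.

The rest of the loop starts on $I$, and it can leave $\overline{Q^{\rm b}}$ only through $I$. To reach distance $r$ from $Q$, it would have to cross the white part of this circuit, which is impossible. \qed

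\pf{Lemma \ref{l.glue}}
Let $v$ be the other endpoint of $\gamma$. Draw a short curve in $Q$ joining two points of $\partial Q$ on either side of $u$, at distance between $d/8$ and $d/4$ from $u$. It separates $u$ from $v$ in $\overline Q$, and its ends lie on $\partial Q^{\rm b}$ and $\partial Q^{\rm w}$. Do the same in $Q'$ around an endpoint $u'$ of $\gamma'$. Join the black end to the black end, and the white end to the white end, by disjoint routes in $\Lambda_{15r}(u)\setminus(Q\cup Q')$. One route may have to pass around $Q'$. This gives a Jordan curve $\Sigma$ separating $u$ from $v$.

Up to distance $r/4$ from $u$, let the two routes follow diverging rays in a half-plane disjoint from $Q$, and likewise near $u'$. We can then follow $\Sigma$ by a thin corridor whose rectangles have width proportional to their distance from $\{u,u'\}$. It has at most $C+C\log(r^2/dd')$ rectangles.

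The chords divide the support of the corridor into two sets. The first consists of the portion along the black route and the portions in $Q^{\rm b}$ and $Q'^{\,\rm b}$. The second is its white counterpart. Apply \eqref{e.corridor} in each set in turn. With probability at least $c(dd'/r^2)^a$, we obtain a black path and a white path from $\gamma$ to $\gamma'$, one along each route.

Complete these paths by subarcs of $\gamma$ and $\gamma'$ to a closed curve $\Sigma'$. The open squares are convex and contain neither $u$ nor $v$, so $\Sigma'$ is homotopic to $\Sigma$ in $\R^2\setminus\{u,v\}$. Its winding numbers around $u$ and $v$ therefore differ. The continuation of $\gamma$ goes from $u$ to $v$, so it meets $\Sigma'$. It can do so only on $\gamma'$, which proves (i).

If $Q$ has radius at least $20r$, then $v$ is outside $\Sigma$, so $\Sigma'$ winds around $u$. Until it meets $\Sigma'$, the continuation from $u$ stays in the convex hull of $\Sigma'$. Since $\gamma'\subset\overline{Q'}$, this proves (ii). \qed

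\pf{Lemma \ref{l.sep}}
Lemma \ref{l.close} gives $\pi(2\rho)\le\tilde\pi(\rho)+2^{-a-1}\pi(\rho)$ for $\rho\ge\rho_0$. Put $x_k=2^{ak}\pi(2^k\rho_0)$ and $y_k=2^{ak}\tilde\pi(2^k\rho_0)$, so that $x_{k+1}\le2^ay_k+x_k/2$. A straight vertical chord has positive probability, hence $x_0\le Cy_0$. By induction, $x_k\le C\max_{j\le k}y_j$. Take the largest $k$ with $2^k\rho_0\le r$. \qed

\pf{Proposition \ref{pr.pi}}
Let $p(n)$ be the $\phi$-probability that $0$ and $(n,0)$ are on the same loop. We may assume that $r:=n/4$ is large. By (P3), $p(n)\le C\pi(r)^2$. Conversely, take $\rho$ from Lemma \ref{l.sep}. By (P3), with probability at least $c\tilde\pi(\rho)^2$, each point lies on a chord with aperture at least $\delta\rho$ of the square of radius $\rho$ around it. Lemma \ref{l.glue} gives
\[
p(n)\ge c(\rho/r)^{2a}\tilde\pi(\rho)^2\ge c\,\pi(r)^2.
\]
Next, $4(-1)^n\langle S_0^zS_n^z\rangle_0$ is the limit as $\beta\to\infty$ of $\E_0[\sigma(0,0)\sigma(n,0)]$, which is the probability that the two points are on the same loop. The FK measures on large tori converge locally to $\phi$, whose loops are finite. Hence $G(n)\asymp p(n)\asymp\pi(n/4)^2$.

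The same correlation can be computed on the square lattice. After a rotation of the odd spins by the angle $\pi$ around $e_z$, the ground state of $H(0)$ is the dominant eigenvector of the transfer matrix of the six-vertex model with weights $(1,1,2)$ \cite{Lieb,MW}. Thus $4\langle S_0^zS_n^z\rangle_0$ is the correlation of two vertical arrows in one row of an infinite cylinder. This six-vertex model is obtained by independently orienting the loops of the model with weight $2$ per loop \cite{BKW}. On a torus, that loop model is again within a factor $4$ of the critical FK model with $q=4$. Two such arrows have product $(-1)^n$ if they are on the same loop, and are conditionally independent otherwise.

The proofs above used only (P1)--(P3), so they apply on the square lattice and give $G(n)\asymp\pi_2(n)^2$. Here Theorem \ref{th.input} allows us to change radii by bounded factors. All the assertions now follow from Theorem \ref{th.input} and the definition of $L(h)$. \qed

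\medskip
We record a consequence. Given points $x_1,\dots,x_k$ and $s\ge1$, set $d_i=s\wedge\min_{j\ne i}|x_i-x_j|$. If $x_i$ shares its loop with another of these points, that loop leaves $\Lambda_{d_i/4}(x_i)$. The squares $\Lambda_{d_i/2}(x_i)$ are disjoint. By (P3) and \eqref{e.scale}, whatever the configuration outside them,
\begin{equation}\label{e.points}
\text{Prob}\bigl[\text{every $x_i$ shares its loop with another $x_j$}\bigr]\le\bigl(C\pi(s)\bigr)^k\prod_{i=1}^k\Bigl(\frac s{1\vee d_i}\Bigr)^\alpha.
\end{equation}

\pf{Proposition \ref{pr.light}}
Reveal the configuration in $\Lambda_{2R}$. By (P4), there is $n_0=n_0(\theta)$ such that, except with probability $\theta/2$, at most $n_0$ chords of $\Lambda_{2R}$ meet $\overline{\Lambda_R}$. Fix one such chord and a direction along it.

Let $J$ be a large integer, $r=R/(20J)$, and $R_i=3R+20ri$ for $0\le i\le J$. If the loop leaves $\Lambda_{R_i}$, let $\gamma_i$ be the chord of $\Lambda_{R_i}$ containing our chord, and let $u_i$ be its endpoint in the chosen direction. We reveal these chords successively. Call step $i<J$ {\it successful} if the loop does not leave $\Lambda_{R_{i+1}}$, or if its arc from $u_i$ to $u_{i+1}$ has length at least $c_1M(r)$. We claim that, for a suitable $c_1>0$, each step is successful with conditional probability at least $c_2>0$. Neither constant depends on $J$, provided that $r\ge\rho_0$.

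If $\gamma_i$ does not exist, there is nothing to prove. If its aperture is less than $\delta r$, Lemma \ref{l.close} gives probability at least $1/2$. Otherwise, let $D$ be the square of radius $r$ centered at distance $5r$ from $u_i$ along an outward normal to $\Lambda_{R_i}$. Continue the loop from $u_i$ until it closes or leaves $\Lambda_{R_{i+1}}$, and let $X$ be the length of this continuation inside $D$.

Take $\rho$ from Lemma \ref{l.sep}. By (P3), a point $x\in D$ on an integer line lies on a chord of $\Lambda_\rho(x)$ with aperture at least $\delta\rho$ with conditional probability at least $c\tilde\pi(\rho)$. By Lemma \ref{l.glue}(ii), the continuation therefore visits $x$ with probability at least $c(\rho/r)^a\tilde\pi(\rho)\ge c\pi(r)$. Integrating over $x$, and using \eqref{e.points} with $k=2$ and $s=r$, we obtain for the conditional moments
\[
\E[X]\ge cM(r),\qquad\E[X^2]\le CM(r)^2.
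\]
The second bound uses $2\alpha<2$. The Paley--Zygmund inequality proves the claim.

Choose $J$ with $2n_0(1-c_2)^J\le\theta/2$. Except with probability $\theta$, there is a successful step for each chord and each direction. Every arc from $\overline{\Lambda_R}$ to $\partial\Lambda_{4R}$ then has length at least $c_1M(r)\ge c_1(20J)^{-2}M(R)$. \qed

\section{Free energy estimates}\label{s.energy}

From now on, $h$ is small and $L=L(h)$. This section gives the estimate on $W$ in Theorem \ref{th.main}.

\begin{proposition}\label{pr.energy}
For each $\lambda\ge1$ there is $C_\lambda$ such that, for $N,\beta\ge20L$,
\[
c\,\frac{N\beta}{L^2}\le\log\E_0[F_h]\le\log\E_0[F_{\lambda h}]\le C_\lambda\frac{N\beta}{L^2}.
\]
Consequently, $W(b)\asymp N/L^2$ for every $(h,K)$-staggered field, with constants depending on $K$.
\end{proposition}

\pf{Proposition \ref{pr.energy}}
Put $V=N\beta$ and $n=V/L^2$. The torus contains $cn$ disjoint squares of radius $5L$. By (P2), in each of them the annulus between radii $L$ and $4L$ has both a black and a white crossing with probability at least $c$. A loop then crosses it. By Proposition \ref{pr.light} with $\theta$ small, and by \eqref{e.scale}, each square contains an arc of length at least $c/h$ with probability at least $c$. The function $\log\cosh$ is superadditive on $[0,\infty)$. Hence $\log\E_0[F_h]\ge\E_0[\log F_h]\ge cn$.

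For the upper bound, write $\E_0[F_{\lambda h}]=\E_0[e^{\lambda hY/2}]$ with $Y=\int\sigma$. The conditional mean of $\sigma(x_1)\cdots\sigma(x_k)$ given the loops vanishes if some $x_i$ is alone on its loop. So \eqref{e.points} bounds the integrand of $\E_0[Y^k]$, for any $s\in[1,L]$.

We integrate using nearest-neighbor graphs, as is done for imaginary chaos in \cite{JSW}. Join each $i$ with $d_i<s$ to its nearest neighbor, breaking ties by a fixed order on pairs. The result is a forest, and each edge accounts for at most two factors in \eqref{e.points}. There are at most $\binom kpk^p$ forests with $p$ edges, and
\[
\int_{|y|<s}\Bigl(\frac s{1\vee|y|}\Bigr)^{2\alpha}dy\le Cs^2.
\]
Integrating each tree from its leaves gives
\[
0\le\E_0[Y^k]\le\bigl(C\pi(s)\bigr)^k\sum_p\binom kp(Cks^2)^pV^{k-p}\le\bigl(C\pi(s)(V+ks^2)\bigr)^k.
\]
For $k\le n$, take $s=L$; then $h\pi(s)V\le Cn$ by \eqref{e.scale}. For $n<k\le V$, take $s=\sqrt{V/k}$; then $h\pi(s)V\le CnL/s=C\sqrt{nk}$. For $k>V$, use $|Y|\le V$ and $h\le C/L$, so that $hV\le C\sqrt{nk}$. In all cases,
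\[
h^k\E_0[Y^k]\le C^k\bigl(n^k+(nk)^{k/2}\bigr).
\]
Summing the exponential series gives $\E_0[F_{\lambda h}]\le e^{C_\lambda n}$.

Finally, $W$ is convex in $b$ and invariant under global rotations. Averaging $b$ with its rotation by the angle $\pi$ around $e_z$, and using \eqref{e.loop}, gives $W(b)\ge W(b^ze_z)\ge W(b^h)$. In the other direction,
\[
W(b)\le\max_{i\in\{x,y,z\}}W(3b^ie_i)\le W(b^{3Kh}).
\]
We conclude by \eqref{e.F}. \qed

\section{The gap in a purely staggered field}\label{s.gap}

In this section the field is $b^h$, so $S^z$ is conserved. Let $E_h(k)$ be the lowest energy in the sector $S^z=k$.

\begin{proposition}\label{pr.gap}
For small $h$ and even $N\ge L^3$, one has $\Delta(b^h)\asymp1/L$ and $m_j(b^h)\asymp1/(hL^2)$.
\end{proposition}

For a set $A$ of sites, let $|A\rangle$ be obtained from the N\'eel state, which is up on even sites, by reversing the spins in $A$ and multiplying by $-1$ for each odd site in $A$. In this basis, $H(b^h)$ is real, has nonpositive off-diagonal entries, and is irreducible in each sector. By Perron--Frobenius, $E_h(k)$ is simple within its sector and has a positive eigenvector. Note that $|A|$ has the same parity as the value of $S^z$ on $|A\rangle$.

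The proposition will follow from three lemmas.

\begin{lemma}\label{l.charged}
For small $h$, even $N\ge L^3$ and $k\ne0$, one has $E_h(k)-E(b^h)\ge c/L$. In particular, the ground state is unique and has $S^z=0$.
\end{lemma}

\begin{lemma}\label{l.trial}
For $1\le k\le N/r_1$, one has $E_h(k)\le E(0)+Ck^2/N$.
\end{lemma}

\begin{lemma}\label{l.spec}
Under the assumptions of Lemma \ref{l.charged}:
\begin{itemize}
\item[(i)] the first excited level contains a state with $S^z$ odd;
\item[(ii)] the sequence $E_h(k)$, $0\le k\le N/2$, is convex.
\end{itemize}
\end{lemma}

\pf{Proposition \ref{pr.gap}}
Lemmas \ref{l.charged} and \ref{l.spec}(i) give $\Delta(b^h)\ge c/L$. Take $k=\lfloor N/L\rfloor$. By Lemma \ref{l.spec}(ii), Lemma \ref{l.trial} and Proposition \ref{pr.energy},
\[
\Delta(b^h)\le E_h(1)-E_h(0)\le\frac{E_h(k)-E_h(0)}k\le\frac{Ck}N+\frac{W(b^h)}k\le\frac CL.
\]
Translation by one site combined with spin reversal is a symmetry, so $m_j(b^h)$ does not depend on $j$. Thus $Nm_j(b^h)$ is the derivative of the convex function $h\mapsto W(b^h)$. It lies between $W(b^h)/h$ and $W(b^{2h})/h$, and Proposition \ref{pr.energy} applies. \qed

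\subsection{Energies of the spin sectors}

Put $w=10L$ and let $\beta$ be a multiple of $2w$. A {\it block} is a square of side $w$ whose vertical sides have half-integer abscissa. A family of blocks is {\it aligned} if they are disjoint and their time intervals belong to one partition of $\R/\beta\Z$ into intervals of length $w$.

\begin{lemma}\label{l.chess}
For each $\eta>0$ there is $\eps>0$ such that, for small $h$ and even $N\ge L^3$, any $n$ aligned blocks are all $\eps$-light with $\P_h$-probability at most $\eta^n$.
\end{lemma}

\pf{Lemma \ref{l.chess}}
Let $\theta>0$, and take $\eps$ from Proposition \ref{pr.light}. Set $k=2\lfloor N/(2w)\rfloor$ and $N'=kw$. The torus of width $N'$ is tiled by $\nu=k\beta/w$ blocks. On this torus, use $F_h\ge1$, $F_h^2\le F_{2h}$ and Proposition \ref{pr.energy} to get
\begin{equation}\label{e.all}
\P_h[\text{all $\nu$ blocks are light}]\le\bigl(4\theta^\nu\,\E_0[F_{2h}]\bigr)^{1/2}\le(C\theta)^{\nu/2}.
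\end{equation}
The constant $C$ does not depend on $\theta$.

We next introduce a transfer operator in the space direction. A state $\xi$ of a half-integer line consists of its marks, together with the signs of the upper and lower bars at each mark. Equip the states with the Poisson measure times the counting measure on signs. This is a finite measure. Let $T(\xi,\xi')$ be the sum of $e^{\frac h2\int\sigma}$ over the sign trajectories on one integer line which are compatible with the states $\xi,\xi'$ on its two sides. This kernel is bounded and symmetric. For width $N$, the quantity \eqref{e.loop} equals $Z_N=\Tr T^N=\|T\|_N^N$, where $\|\cdot\|_p$ is the Schatten norm.

Let $T_*$ be the kernel of $w$ consecutive lines, restricted to the event that all blocks in that column are light. Lightness is invariant under reflections, so $T_*$ is symmetric. Since $k$ is even, \eqref{e.all} says that $\|T_*\|_k^k\le Z_{N'}(C\theta)^{\nu/2}$. On the torus of width $N$, let $p$ be the probability that $i$ given disjoint columns consist of light blocks. H\"older's inequality for Schatten norms and $k\le N/w$ give
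\[
p\le\frac{\|T_*\|_{N/w}^i\,\|T\|_N^{N-iw}}{Z_N}
\le\Bigl[(C\theta)^{\beta/(2w)}\bigl(Z_{N'}^{1/N'}/Z_N^{1/N}\bigr)^w\Bigr]^i.
\]
Comparing the two Hamiltonians, we have $|\log Z_N-\log Z_{N'}|\le Cw\beta$, and also $|\log Z_N|\le CN\beta$. Therefore
\begin{equation}\label{e.row}
p^{w/\beta}\le\bigl((C\theta)^{1/2}e^{Cw^3/N}\bigr)^i\le(C\theta^{1/2})^i.
\end{equation}

Given the signs at two opposite times, the two halves of the torus are independent and their laws are mirror images. So $\P_h$ is reflection positive in time. The chessboard estimate \cite{FILS} bounds the probability of an intersection of events, one in each of the $\beta/w$ rows, by the product of the powers $w/\beta$ of the probabilities of these events repeated by reflection in every row. By \eqref{e.row}, the probability in the lemma is at most $(C\theta^{1/2})^n$. Choose $\theta$ small. \qed

\pf{Lemma \ref{l.charged}}
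Cover the torus by closed {\it cells} of radius $L$, centered at the points $(\frac12+2Li,2Li')$ with $0\le i<\lceil N/(2L)\rceil$ and $0\le i'<\beta/(2L)$. Cells are adjacent if they meet. Attach to each cell the concentric block, and put $n=\beta/(4L)$.

The cells met by a loop with ${\rm wind}(\ell)\ne0$ contain a self-avoiding path of $n$ cells starting in the row $i'=0$. There are at most $NC^n$ such paths. Among any $n/2$ cells, one can select $cn$ whose blocks are aligned. By Lemma \ref{l.chess}, the probability that some path has at least half of its blocks light is at most $N(2C)^n\eta^{cn}$. Fix $\eta$, and hence $\eps$, so that this is at most $Ne^{-n}$.

Outside this event, a winding loop has an arc longer than $\eps M(L)$ in each of $n/2$ blocks. The blocks have bounded overlap, so $h|\ell|\ge cn$ by \eqref{e.scale}. Given the loops, $\ell$ has sign $-1$ with probability at most $e^{-h|\ell|}$. There are at most $N$ winding loops, and by \eqref{e.wind} one of them has sign $-1$ whenever $S^z\ne0$. Hence
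\[
\P_h[S^z\ne0]\le2Ne^{-c\beta/L}.
\]
As $\beta\to\infty$ with $N$ fixed, $-\beta^{-1}\log\P_h[S^z=k]$ tends to $E_h(k)-E(b^h)$. \qed

\pf{Lemma \ref{l.trial}}
At zero field, the lowest state of a sector is invariant under translation up to a phase, so its staggered magnetization vanishes. Using it as a trial state gives $E_h(k)\le E_0(k)$.

Divide the torus into $2k$ vertical strips of width of order $N/k$. Ask for a circuit winding in time in each strip, alternately black and white. By (P1) and (P2), for $\beta\ge N$ each circuit exists with probability at least $e^{-C\beta k/N}$ given the other strips. So all of them exist with $\P_0$-probability at least $ce^{-C\beta k^2/N}$.

On this event, the winding loops have winding number $\pm1$. Their number is even, and lies between $2k$ and $N$. By \eqref{e.wind}, $S^z=k$ with conditional probability at least $2^{-N}$. Letting $\beta\to\infty$ gives $E_0(k)-E(0)\le Ck^2/N$. \qed

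\subsection{Lee--Yang property and the lowest excitation}

Fix a unit vector $e\in\R^3$. A product vector $\Omega=\bigotimes_j\Omega_j$ is {\it admissible} if $(-1)^j\langle\Omega_j,(e\cdot S)\Omega_j\rangle>0$ for all $j$. A vector $\psi$ is {\it stable} if $\langle\Omega,\psi\rangle\ne0$ for every admissible $\Omega$. Admissible vectors are stable, because orthogonal spin states point in opposite directions.

The next lemma is a form of the quantum Lee--Yang theorem of Asano \cite{Asano} and Suzuki--Fisher \cite{SF}. See \cite{WBGL,Wei} for formulations in terms of tensors and stable polynomials. We give a proof since we need complex fields in all directions.

\begin{lemma}\label{l.LY}
Let $b_j\in\C^3$ satisfy $(-1)^j\re b_j\cdot e\ge|\im b_j|$ for all $j$. For $t\ge0$, the operators $e^{tb_j\cdot S_j}$ and $e^{-tH(b)}$ preserve stability.
\end{lemma}

\pf{Lemma \ref{l.LY}}
Rotate so that $e=e_z$, and take $j$ even; the odd case is symmetric. For $\omega(t)=e^{t\bar b_j\cdot S}\Omega_j$, the spin commutation relations give
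\[
\frac d{dt}\langle\omega,S^z\omega\rangle=\tfrac12\re b_j^z\,\|\omega\|^2-\langle\omega,(\im b_j\times e_z)\cdot S\,\omega\rangle\ge0.
\]
So the adjoint of $e^{tb_j\cdot S_j}$ preserves admissibility, which proves the first assertion.

The operator $e^{-tS_j\cdot S_{j+1}}$ is a positive multiple of $1+\tau P$, where $\tau\ge0$ and $P$ is the projection on the singlet. After pairing the other sites with admissible factors, we must show that $\langle\Omega,(1+\tau P)\chi\rangle\ne0$ for a stable two-site vector $\chi$. The group $SU(1,1)$ preserves the form $\langle\omega,S^z\omega\rangle$, acts transitively on its positive lines, and commutes with $P$ when it acts on both sites. We may therefore assume that $\Omega=\up\otimes(\dn+\bar y\up)$ with $|y|<1$.

Normalize $\chi_{\up\dn}=1$. Stability says that
\[
1+x\chi_{\dn\dn}+y\chi_{\up\up}+xy\chi_{\dn\up}\ne0\qquad\text{for all }|x|,|y|<1.
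\]
Taking $x=0$ gives $|\chi_{\up\up}|\le1$. Taking $x=y$ and considering the product of the roots gives $|\chi_{\dn\up}|\le1$. Thus
\[
\langle\Omega,(1+\tau P)\chi\rangle=1+y\chi_{\up\up}+\tfrac\tau2(1-\chi_{\dn\up})
\]
has positive real part. Finally, by Hurwitz's theorem a nonzero limit of stable vectors is stable. The Trotter formula completes the proof. \qed

\pf{Lemma \ref{l.spec}}
Apply Lemma \ref{l.LY} to $H=H(b^h)$ with $e=e_x$. The vector $\sum_Az^A|A\rangle$, where $z^A=\prod_{j\in A}z_j$, has factors $\up+z_j\dn$ on even sites and $\dn-z_j\up$ on odd sites. It is admissible when all $\re z_j>0$. Hence
\[
\mathcal K_t(z,z'):=\sum_{A,A'}\langle A|e^{-tH}|A'\rangle\,z^Az'^{A'}
\]
does not vanish when all its variables have positive real part.

(i) Every monomial of $\mathcal K_t$ has even degree. So $p_t(x,y):=\mathcal K_t(ix,iy)$ is a real polynomial, affine in each variable, with no zero when all variables are in the upper half-plane. Such polynomials satisfy the Rayleigh inequality \cite[Theorem 5.6]{Branden}:
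\begin{equation}\label{e.Ray}
p_t\,\partial_{x_j}\partial_{y_j}p_t\le\partial_{x_j}p_t\,\partial_{y_j}p_t\qquad\text{on }\R^{2N}.
\end{equation}
Identify a vector $\psi$ with the polynomial $\psi(z)=\sum_A\langle A|\psi\rangle z^A$. The ground state $\psi_0$ is even and has $\psi_0(0)>0$. Suppose that the first excited level has no state with $S^z$ odd. It then has a real orthonormal basis $\psi_1,\dots,\psi_n$ of even polynomials. The functions $f_l(x)=\psi_l(ix)/\psi_0(ix)$ are {\it real} for real $x$ near $0$. There, the spectral decomposition of $e^{-tH}$ gives, as $t\to\infty$,
\[
e^{t\Delta(b^h)}\,\partial_{x_j}\partial_{y_j}\log p_t(x,y)\longrightarrow\sum_{l=1}^n\partial_jf_l(x)\,\partial_jf_l(y).
\]
The left side is nonpositive by \eqref{e.Ray}. Taking $y=x$, we find that every $f_l$ is constant. Then $\psi_l$ is a multiple of $\psi_0$, a contradiction.

(ii) Set $z_j=z_j'=s$ on odd sites, and let the other variables tend to $0$. Since $S^z$ is conserved, $\mathcal K_t$ becomes $\sum_{k=0}^{N/2}a_ks^{2k}$. Here $a_k=\langle v_k,e^{-tH}v_k\rangle>0$, and $v_k$ is the sum of the $|A\rangle$ over sets of $k$ odd sites. By Hurwitz's theorem, this polynomial has no zero with $\re s>0$. So $\sum_ka_k\zeta^k$ has only negative zeros, and Newton's inequalities give $a_k^2\ge a_{k-1}a_{k+1}$. By Perron--Frobenius, $-t^{-1}\log a_k\to E_h(k)$ as $t\to\infty$. \qed

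\section{General magnetic fields}\label{s.general}

It remains to compare an $(h,K)$-staggered field with $b^h$.

\begin{proposition}\label{pr.Harnack}
Under the assumptions of Proposition \ref{pr.gap}, let $b$ be $(h,K)$-staggered. Then $\Delta(b)/\Delta(b^h)$ and $m_j(b)/m_j(b^h)$ both lie in $[e^{-8K},e^{8K}]$.
\end{proposition}

Put $H_s=H((1-s)b^h+sb)$ and $\varrho=1/(4K)$. Let $U$ be the set of complex $s$ at Euclidean distance less than $\varrho$ from $[0,1]$. Since $|b_j-b_j^h|\le2Kh$, Lemma \ref{l.LY} applies to $H_s$ with $e=e_z$ for every $s\in U$.

\begin{lemma}\label{l.branch}
The ground state energy of $H_s$ at $s=0$ extends to a holomorphic eigenvalue $\mathcal E(s)$ on $U$. It is algebraically simple, and all other eigenvalues have strictly larger real part. For admissible $\Omega,\Omega'$,
\begin{equation}\label{e.rate}
t^{-1}\log|\langle\Omega,e^{-tH_s}\Omega'\rangle|\longrightarrow-\re\mathcal E(s)\qquad\text{as }t\to\infty.
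\end{equation}
\end{lemma}

\pf{Lemma \ref{l.branch}}
At $s=0$, the ground state is simple. It is stable, being the limit of the normalized vectors $e^{-tH(b^h)}|\emptyset\rangle$. By analytic perturbation theory, $\mathcal E$ is defined and \eqref{e.rate} holds near $s=0$.

By Lemma \ref{l.LY}, the functions on the left of \eqref{e.rate} are harmonic on $U$. They are bounded above uniformly in $t\ge1$. Harnack's compactness principle and unique continuation show that they converge on all of $U$ to a harmonic function, which does not depend on $\Omega,\Omega'$. Since $U$ is convex, this extends $\mathcal E$ holomorphically to $U$. By the identity theorem, $\mathcal E(s)$ remains an eigenvalue. Admissible vectors span the space, so \eqref{e.rate} and the spectral radius formula show that no eigenvalue has smaller real part.

Consider
\[
q(s,\lambda):=\lambda^{-1}\det\bigl(\lambda+\mathcal E(s)-H_s\bigr).
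\]
This is a monic polynomial in $\lambda$, with holomorphic coefficients and no zero with $\re\lambda<0$. For purely imaginary $\lambda$, including $\lambda=0$, Hurwitz's theorem shows that $q(\cdot,\lambda)$ either has no zero or vanishes identically. The second case is excluded at $s=0$. \qed

\pf{Proposition \ref{pr.Harnack}}
Let $\vartheta(s)$ be the maximum of $|\arg\lambda|$ over the roots of $q(s,\cdot)$. By Lemma \ref{l.branch}, $\vartheta$ is continuous and $\vartheta<\pi/2$. Outside a discrete set, the roots are locally holomorphic, so $\vartheta$ is locally a maximum of harmonic functions there. Hence $\vartheta$ is subharmonic on $U$. It vanishes for real $s$, since $H_s$ is then self-adjoint.

Fix $s_0\in[0,1]$, and apply the maximum principle in the upper half-disc of radius $\varrho$ around $s_0$. Seen from $s_0+iy$, the semicircle has harmonic measure $\frac4\pi\arctan(y/\varrho)$. Thus $\vartheta(s_0+iy)\le2y/\varrho=8Ky$. By Rellich's theorem, the roots can be labeled so that each root $\lambda(s)$ is analytic near $s_0$, and it is positive for real $s$. Then
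\[
\arg\lambda(s_0+iy)=y\,\lambda'(s_0)/\lambda(s_0)+O(y^2),
\]
so $|\lambda'(s_0)|\le8K\lambda(s_0)$. The gap is the smallest root, so its logarithm is $8K$-Lipschitz on $[0,1]$. This proves the first assertion.

For the second, let $\Omega$ be the N\'eel state and set
\[
\mu_t(s):=\frac{\langle\Omega,e^{-tH_s}(-1)^jS_j^z\,e^{-tH_s}\Omega\rangle}{\langle\Omega,e^{-2tH_s}\Omega\rangle}.
\]
This function is holomorphic on $U$. By \eqref{e.rate}, $\Omega$ is not orthogonal to the ground state at $s=0$ or $s=1$. Hence $\mu_t(0)\to m_j(b^h)>0$ and $\mu_t(1)\to m_j(b)$ as $t\to\infty$.

Replace $(-1)^jS_j^z$ in the numerator by $e^{\zeta(-1)^jS_j^z}$ with $\re\zeta>0$. This operator preserves stability: $\re\zeta$ is covered by Lemma \ref{l.LY}, and $\im\zeta$ only rotates the spin around $e_z$. Therefore
\[
(1+2\mu_t(s))+\xi\,(1-2\mu_t(s))\ne0\qquad\text{for }s\in U\text{ and }0<|\xi|<1,
\]
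where $\xi=e^{-\zeta}$. For large $t$, Hurwitz's theorem extends this to $\xi=0$, because $\mu_t(0)>0$. So $|1-2\mu_t|\le|1+2\mu_t|$, that is, $\re\mu_t\ge0$ on $U$. Harnack's inequality gives $|\frac d{ds}\log\re\mu_t|\le2/\varrho=8K$ on $[0,1]$. Integrate in $s$ and let $t\to\infty$. \qed

\pf{Theorem \ref{th.main}}
Proposition \ref{pr.pi} gives the asymptotics of $L(h)$, and Proposition \ref{pr.energy} gives the estimate on $W(b)$. The estimates on $\Delta(b)$ and $m_j(b)$ follow from Propositions \ref{pr.gap} and \ref{pr.Harnack}. \qed

\begin{thebibliography}{99}\small
\bibitem{AGSZ} I.~Affleck, D.~Gepner, H.~J.~Schulz and T.~Ziman. Critical behaviour of spin-$s$ Heisenberg antiferromagnetic chains: analytic and numerical results. {\it J. Phys. A} 22 (1989).
\bibitem{AO} I.~Affleck and M.~Oshikawa. Field-induced gap in Cu benzoate and other $S=1/2$ antiferromagnetic chains. {\it Phys. Rev. B} 60 (1999).
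\bibitem{AB} M.~Aizenman and A.~Burchard. H\"older regularity and dimension bounds for random curves. {\it Duke Math. J.} 99 (1999).
\bibitem{ADW} M.~Aizenman, H.~Duminil-Copin and S.~Warzel. Dimerization and N\'eel order in different quantum spin chains through a shared loop representation. {\it Ann. Henri Poincar\'e} 21 (2020).
\bibitem{AN} M.~Aizenman and B.~Nachtergaele. Geometric aspects of quantum spin states. {\it Comm. Math. Phys.} 164 (1994).
\bibitem{Asano} T.~Asano. Theorems on the partition functions of the Heisenberg ferromagnets. {\it J. Phys. Soc. Japan} 29 (1970).
\bibitem{BKW} R.~J.~Baxter, S.~B.~Kelland and F.~Y.~Wu. Equivalence of the Potts model or Whitney polynomial with an ice-type model. {\it J. Phys. A} 9 (1976).
\bibitem{BM} F.~Bonetto and V.~Mastropietro. Critical indices in a $d=1$ filled-band Fermi system. {\it Phys. Rev. B} 56 (1997).
\bibitem{Branden} P.~Br\"and\'en. Polynomials with the half-plane property and matroid theory. {\it Adv. Math.} 216 (2007).
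\bibitem{BGLW} S.~Bravyi, D.~Gosset, Y.~Liu and B.~Wong. Efficient quantum algorithm for Heisenberg spin systems. arXiv:2607.14401.
\bibitem{CGNa} F.~Camia, C.~Garban and C.~M.~Newman. The Ising magnetization exponent on $\Z^2$ is $1/15$. {\it Probab. Theory Related Fields} 160 (2014).
\bibitem{CGNb} F.~Camia, C.~Garban and C.~M.~Newman. Planar Ising magnetization field II. Properties of the critical and near-critical scaling limits. {\it Ann. Inst. H. Poincar\'e Probab. Statist.} 52 (2016).
\bibitem{CJN} F.~Camia, J.~Jiang and C.~M.~Newman. Exponential decay for the near-critical scaling limit of the planar Ising model. {\it Comm. Pure Appl. Math.} 73 (2020).
\bibitem{Chen} H.-B.~Chen, H.~Duminil-Copin, T.~He, F.~Jacopin, D.~Krachun, I.~Manolescu and J.~Xia. Critical exponents for planar random-cluster model with cluster-weight $q=4$. arXiv:2605.30030.
\bibitem{Dender} D.~C.~Dender, P.~R.~Hammar, D.~H.~Reich, C.~Broholm and G.~Aeppli. Direct observation of field-induced incommensurate fluctuations in a one-dimensional $S=1/2$ antiferromagnet. {\it Phys. Rev. Lett.} 79 (1997).
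\bibitem{DKLM} H.~Duminil-Copin, K.~K.~Kozlowski, P.~Lammers and I.~Manolescu. Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$. arXiv:2603.06268.
\bibitem{DLM} H.~Duminil-Copin, J.-H.~Li and I.~Manolescu. Universality for the random-cluster model on isoradial graphs. {\it Electron. J. Probab.} 23 (2018).
\bibitem{DM} H.~Duminil-Copin and I.~Manolescu. Planar random-cluster model: scaling relations. {\it Forum Math. Pi} 10 (2022).
\bibitem{DST} H.~Duminil-Copin, V.~Sidoravicius and V.~Tassion. Continuity of the phase transition for planar random-cluster and Potts models with $1\le q\le4$. {\it Comm. Math. Phys.} 349 (2017).
\bibitem{FILS} J.~Fr\"ohlich, R.~Israel, E.~H.~Lieb and B.~Simon. Phase transitions and reflection positivity. I. {\it Comm. Math. Phys.} 62 (1978).
\bibitem{JSW} J.~Junnila, E.~Saksman and C.~Webb. Imaginary multiplicative chaos: moments, regularity and connections to the Ising model. {\it Ann. Appl. Probab.} 30 (2020).
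\bibitem{Kesten} H.~Kesten. Scaling relations for 2D-percolation. {\it Comm. Math. Phys.} 109 (1987).
\bibitem{KR} F.~R.~Klausner and A.~Raoufi. Mass scaling of the near-critical 2D Ising model using random currents. {\it J. Stat. Phys.} 188 (2022).
\bibitem{Lieb} E.~H.~Lieb. Exact solution of the F model of an antiferroelectric. {\it Phys. Rev. Lett.} 18 (1967).
\bibitem{LSM} E.~H.~Lieb, T.~Schultz and D.~Mattis. Two soluble models of an antiferromagnetic chain. {\it Ann. Physics} 16 (1961).
\bibitem{MW} B.~M.~McCoy and T.~T.~Wu. Hydrogen-bonded crystals and the anisotropic Heisenberg chain. {\it Nuovo Cimento B} 56 (1968).
\bibitem{OA} M.~Oshikawa and I.~Affleck. Field-induced gap in $S=1/2$ antiferromagnetic chains. {\it Phys. Rev. Lett.} 79 (1997).
\bibitem{RT} C.~Rayudu and J.~Takahashi. Spectral gap of Lee-Yang Hamiltonians. arXiv:2607.10765.
\bibitem{SF} M.~Suzuki and M.~E.~Fisher. Zeros of the partition function for the Heisenberg, ferroelectric, and general Ising models. {\it J. Math. Phys.} 12 (1971).
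\bibitem{Wei} D.~Wei. Generators of stability-preserving semigroups, spectral gaps, and classical ground-state computation. arXiv:2609.26802.
\bibitem{WBGL} B.~Wong, S.~Bravyi, D.~Gosset and Y.~Liu. Lee-Yang tensors and Hamiltonian complexity. arXiv:2602.03605.
\end{thebibliography}

\end{document}
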